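\documentclass[a4paper,12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\MoA}{M_0A}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\gz}{\langle z\rangle}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\hS}{\widehat\Sigma}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Approximation Property and Quasi-Isometries of Finitely Generated Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
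We construct two finitely generated groups $G$ and $G'$ with bi-Lipschitz equivalent word metrics, such that $G'$ is weakly amenable with Cowling--Haagerup constant $1$ and has the Haagerup property, whereas $G$ does not have the approximation property (AP) of Haagerup and Kraus. Thus the AP is not a quasi-isometry invariant. As an application, the uniform Roe algebra of a group does not determine whether its reduced $C^*$-algebra has the operator approximation property.
\end{abstract}

\section*{Introduction}
Let $G$ be a discrete group. The space $\MoA(G)$ of \emph{Herz--Schur multipliers} consists of the functions $\varphi:G\to\C$ which can be written as
\begin{equation}\label{PQ}
\varphi(y^{-1}x)=\ip{P(x)}{Q(y)}\qquad(x,y\in G)
\end{equation}
with bounded maps $P,Q$ from $G$ to a Hilbert space. The norm $\|\varphi\|_{\MoA(G)}$ is the least possible value of $\|P\|_\infty\|Q\|_\infty$. It equals the completely bounded norm of the map $\lambda(g)\mapsto\varphi(g)\lambda(g)$, where $\lambda$ is the left regular representation (cf.~\cite{BF}, \cite{Jol}). For $f$ in the group algebra $\C[G]$ put
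\[
\|f\|_*=\sup\Big\{\Big|\sum_{g\in G}f(g)\varphi(g)\Big|\;:\;\|\varphi\|_{\MoA(G)}\leq1\Big\}.
\]
The completion of $\C[G]$ in this norm is a predual of $\MoA(G)$. Following Haagerup and Kraus~\cite{HK}, one says that $G$ has the \emph{approximation property} (AP) if the constant function $1$ lies in the weak$^*$ closure of the finitely supported functions.

If $1$ is the pointwise limit of a net of finitely supported functions which is bounded in $\MoA(G)$, then $G$ is called \emph{weakly amenable}, and the best bound is the \emph{Cowling--Haagerup constant} $\Lambda(G)$, cf.~\cite{CH}. If the functions are only required to vanish at infinity, one obtains the \emph{weak Haagerup property} of~\cite{Knu}. If in addition they are positive definite, one obtains the \emph{Haagerup property}. For discrete groups,
\[
\text{amenable}\implies\text{weakly amenable}\implies\text{AP}\implies\text{exact},
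\]
cf.~\cite[Chapter~12]{BO}. Among finitely generated groups the first and the last of these properties are quasi-isometry invariants, by F\o lner's criterion and by~\cite{Oza}, respectively. Answering a question from~\cite{CTV}, Carette obtained the following result.

\begin{proposition}[\cite{Car}]
There are two quasi-isometric finitely generated groups, of which one is weakly amenable and has the Haagerup property, while the other has neither property.
\end{proposition}

Both of Carette's groups have the AP. Indeed, they are discrete subgroups of groups of the form $\mathrm{Aut}(\mathcal T)\times(\R^2\rtimes\mathbb F_n)$ with $\mathcal T$ a locally finite tree, and the AP, unlike weak amenability, is stable under extensions~\cite{HK}. The AP also passes in both directions between a locally compact group and its lattices~\cite{HK}, and Ishan proved in~\cite{Ish} that it is a measure equivalence invariant. As far as we know, it has remained open whether it is a quasi-isometry invariant. Our main result (Theorem~\ref{noAP}, \ref{WA} and~\ref{QI}) shows that it is not.

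\begin{theorem}\label{main}
There exist finitely generated groups $G$ and $G'$ such that:
\begin{itemize}
\item[(i)] $G$ has neither the AP nor the weak Haagerup property.
\item[(ii)] $G'$ is weakly amenable with $\Lambda(G')=1$ and has the Haagerup property.
\item[(iii)] There is a bijection of $G$ onto $G'$ which is bi-Lipschitz for the word metrics.
\end{itemize}
\end{theorem}

To prove (i) we find probability measures on $G$ which tend to $0$ pointwise and form a Cauchy sequence for $\|\cdot\|_*$. The required estimates are collected in section~\ref{estimates}. Write $p_F\in\C[G]$ for the uniform probability measure on a finite subgroup $F$.

In section~\ref{amenable} we construct a finitely generated amenable group $B=A\rtimes\gz$ with finite subgroups $W_k$ and probability measures $\sigma_k$ on $\gz$ such that
\begin{equation}\label{move1}
p_{W_k}\sigma_k\approx p_{W_k}\sigma_kp_{W_{k+1}}
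\end{equation}
in the norm $\|\cdot\|_*$. Each $W_k$ contains a large central subgroup $N_k$ of $B$ (cf.~Theorem~\ref{thmB}).

In section~\ref{square} we construct a group $\Gamma$ acting on a CAT(0) square complex, and a central extension $\tG$ of $\Gamma$ by $\gz$. The group $\tG$ contains two copies $N_{1,k},N_{2,k}$ of each $N_k$, and
\begin{equation}\label{move2}
p_{N_{1,k}}p_{N_{2,k}}\approx p_{N_{1,k}}p_{N_{2,k}}z,
\end{equation}
although the extension is trivial up to a bounded error (cf.~Theorem~\ref{thmGamma}).

In section~\ref{amalgam} we obtain $G$ by amalgamating $\tG$ with two copies of $B$. There \eqref{move2} supplies the average over $\gz$ needed in~\eqref{move1}, and \eqref{move1} supplies the finite groups needed in the next instance of~\eqref{move2}. The group $G'$ is built in the same way from $\Gamma\times\gz$. Consequences for operator algebras are given in section~\ref{applications}.

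The first exact groups without the AP were found by Lafforgue and de la Salle~\cite{LS}. Their examples, and the later ones in~\cite{HL} and~\cite{LSW}, are lattices in higher rank groups or buildings. The use of a Cauchy sequence of measures to disprove the AP comes from~\cite{LS} and~\cite{HL}, and goes back to Lafforgue's work~\cite{Laf}. Products of averages over subgroups, modified one factor at a time, were used for $SL_3(\Z)$ by Oppenheim~\cite{Opp} and recently by de Laat~\cite{dL}. On the geometric side, we use Gersten's idea that a bounded central extension is quasi-isometric to a direct product~\cite{Ger}, and the principle that negative curvature forces boundedness (cf.~\cite{NeR}). We glue the resulting maps along a tree, as Kapovich and Leeb did for graph manifolds in~\cite{KL}.

\section{Estimates for Herz--Schur multipliers}\label{estimates}
We identify $g\in G$ with the point mass at $g$. Products in $\C[G]$ are convolutions, $f^*(g)=\overline{f(g^{-1})}$, and all probability measures are finitely supported. Restriction to a subgroup does not increase the Herz--Schur norm. Hence an upper bound for $\|f\|_*$ which holds in a subgroup also holds in $G$.

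\begin{lemma}\label{basic}
Let $f\in\C[G]$.
\begin{itemize}
\item[(i)] For probability measures $\mu,\nu$ we have $\|\mu f\nu\|_*\leq\|f\|_*\leq\|f\|_1$.
\item[(ii)] If $f$ is supported in an amenable subgroup, then $\|f\|_*\leq\|\lambda(f)\|$.
\item[(iii)] If $f=\sum_{i,j=1}^nJ_{i,j}\,g_i^{-1}g_j'$ with $g_i,g_j'\in G$ and $J\in M_n(\C)$, then $\|f\|_*\leq n\|J\|$.
\end{itemize}
\end{lemma}
\begin{proof}
The Herz--Schur norm dominates the supremum norm and is invariant under left and right translations, which gives (i). Let $\|\varphi\|_{\MoA(G)}\leq1$. The trivial character of an amenable group is continuous on its reduced $C^*$-algebra, so in case (ii)
\[
\Big|\sum_gf(g)\varphi(g)\Big|\leq\Big\|\sum_gf(g)\varphi(g)\lambda(g)\Big\|\leq\|\lambda(f)\|.
\]
In case (iii), \eqref{PQ} gives
\[
\Big|\sum_{i,j}J_{i,j}\ip{P(g_j')}{Q(g_i)}\Big|\leq\|J\|\Big(\sum_j\|P(g_j')\|^2\Big)^{\frac12}\Big(\sum_i\|Q(g_i)\|^2\Big)^{\frac12}\leq n\|J\|.\qedhere
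\]
\end{proof}

\begin{lemma}\label{criterion}
Let $(\mu_k)$ be probability measures on $G$ with $\|\mu_k\|_\infty\to0$ and $\sum_k\|\mu_{k+1}-\mu_k\|_*<\infty$. Then $G$ has neither the AP nor the weak Haagerup property.
\end{lemma}
\begin{proof}
The limit of $(\mu_k)$ in the predual is a weak$^*$ continuous functional on $\MoA(G)$. It takes the value $1$ at the constant function $1$ and vanishes on $\MoA(G)\cap c_0(G)$. So $1$ is not in the weak$^*$ closure of $\MoA(G)\cap c_0(G)$. This excludes both properties, since a bounded net which converges pointwise converges weak$^*$.
\end{proof}

The next lemma is a form of the familiar estimate for Heisenberg groups.

\begin{lemma}\label{heis}
Let $V$ be a finite dimensional vector space over a finite field $F$. Let $a,b:V\to G$ and $c:V\otimes_FV\to G$ be group homomorphisms such that the image of $c$ commutes with the images of $a$ and $b$, and
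\[
b(w)a(v)=a(v)b(w)c(v\otimes w)\qquad(v,w\in V).
\]
If $p_a,p_b,p_c$ are the uniform measures on the three images, then
\[
\|\lambda(p_ap_b(1-p_c))\|\leq|F|^{-\frac12}.
\]
\end{lemma}
\begin{proof}
We omit $\lambda$ from the notation. The range of $1-p_c$ is the orthogonal sum of the subspaces on which $c$ acts by a non-trivial character $\chi$ of $V\otimes_FV$. Such a subspace is invariant under $a$ and $b$, and on it
\[
p_ab(w)p_a=p_ab(w)a(v)p_a=\chi(v\otimes w)\,p_ab(w)p_a\qquad(v,w\in V).
\]
Hence $p_ab(w)p_a=0$ unless $w$ lies in $V_0=\{w:\chi(v\otimes w)=1\text{ for all }v\}$. This is a proper $F$-subspace of $V$, so $\|p_ap_b\|^2=\|p_ap_bp_a\|\leq|V_0|/|V|\leq|F|^{-1}$.
\end{proof}

Let $E$ be a finite field of characteristic $2$ with $q$ elements, and let $\psi:E\to\{\pm1\}$ be a non-trivial additive character. For $u=(u_1,u_2)$ and $w=(w_1,w_2)$ in $E^2$ write
\[
u\sim w\quad\mbox{if}\quad u_2+w_2=u_1w_1+1,
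\]
and define $h(u,w)\in\{0,1\}$ by $(-1)^{h(u,w)}=\psi(u_1^2w_1)$. Let $\Theta(E)$ be the bipartite graph on two copies of $E^2$ whose edges are the $q^3$ pairs $(u,w)$ with $u\sim w$. Note that $u=w=0$ is not such a pair. Put $J_{u,w}=(-1)^{h(u,w)}$ if $u\sim w$, and $J_{u,w}=0$ otherwise.

\begin{lemma}\label{graph}
The graph $\Theta(E)$ is connected and has no cycle of length less than $6$. Moreover, $\sum_{u,w}J_{u,w}=q^2$ and $\|J\|\leq\sqrt{2q}$.
\end{lemma}
\begin{proof}
Two distinct vertices $u,u'$ on the first side have exactly one common neighbor if $u_1\neq u_1'$, and none otherwise. As no vertex is isolated, the first claim follows. Next, $\sum J_{u,w}=q\sum_{u_1,w_1}\psi(u_1^2w_1)=q^2$.

For $\theta\in E$ and $f\in\ell^2(E)$, the matrix $J$ maps the function $f(w_1)\psi(\theta w_2)$ to
\[
\psi(\theta)\,\hat f(u_1^2+\theta u_1)\,\psi(\theta u_2),\qquad\mbox{where}\quad\hat f(t)=\sum_{s\in E}f(s)\psi(st).
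\]
Different values of $\theta$ give orthogonal subspaces, which span $\ell^2(E^2)$. Since $\|\hat f\|_2^2=q\|f\|_2^2$ and $u_1\mapsto u_1^2+\theta u_1$ is at most two-to-one, $\|J\|^2\leq2q$.
\end{proof}

\section{An amenable group with a large center}\label{amenable}
For $k\in\N=\{1,2,\ldots\}$ put
\[
L_k=2^k,\qquad r_k=2^{k^2},\qquad N_k=(\Z/2\Z)^{36k^2},\qquad M=\bigoplus_{k=1}^\infty N_k.
\]
When $z$ is a group element, we write
\[
\sigma_k=\frac1{L_k}\sum_{j=1}^{L_k}z^{-jr_k}\qquad\mbox{and}\qquad g^{(t)}=z^tgz^{-t}\quad(t\in\Z).
\]

\begin{theorem}\label{thmB}
There is a group $B=A\rtimes\gz$, with $A$ locally finite and $z$ of infinite order, and there are finite subgroups $W_k\subseteq A$ $(k\in\N)$ such that:
\begin{itemize}
\item[(i)] $B$ is generated by $W_1$ and $z$.
\item[(ii)] $M$ is a central subgroup of $B$, and $N_k\subseteq W_k$ for all $k$.
\item[(iii)] $\|\lambda(p_{W_k}\sigma_k(1-p_{W_{k+1}}))\|\leq2^{(1-k)/2}$ for all $k$.
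\end{itemize}
\end{theorem}

The elements of $W_{k+1}$ will be products of commutators between distant translates of $W_k$. To arrange this we iterate the classical device of producing prescribed elements as commutators in a wreath product (cf.~\cite{NN}).

Let $V_k$ be a vector space of dimension $2^{k+4}$ over the field with $4^k$ elements, and let $V_k\otimes V_k$ be the tensor product over that field. Put $\mathcal W_k=V_k\times V_k\times N_k$. All these groups are elementary abelian $2$-groups, and
\begin{align*}
\log_2|\mathcal W_{k+1}|^{L_k}&=2^k\big(128(k+1)2^k+36(k+1)^2\big)\\
&\leq328k\,4^k<512k\,4^k=\log_2|V_k\otimes V_k|.
\end{align*}
We can therefore fix additive surjections
\[
(\theta_{k,1},\ldots,\theta_{k,L_k}):V_k\otimes V_k\to(\mathcal W_{k+1})^{L_k}.
\]

Put $\Omega_k=V_k^{\Z}\times N_k$ and $\Omega=\prod_k\Omega_k$. We write $x_k:\Z\to V_k$ for the $V_k^{\Z}$-component of a point $\omega\in\Omega$. Let $M$ act on $\Omega$ by translating the $N_k$-components. Let $z$ replace every $x_k$ by $x_k(\,\cdot\,-1)$ and leave the $N_k$-components alone. For $v\in V_k$ let $a_k(v)$ be the permutation which adds $v$ to $x_k(0)$, so that $a_k(v)^{(t)}$ adds $v$ to $x_k(t)$. We say that a permutation has \emph{level at least $k$} if it is the product of the identity on $\prod_{l<k}\Omega_l$ and a permutation of $\prod_{l\geq k}\Omega_l$.

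\begin{lemma}\label{recursion}
There are homomorphisms $c_k$, $b_k$ and $\rho_k$ from $V_k\otimes V_k$, $V_k$ and $\mathcal W_k$, respectively, into the permutation group of $\Omega$, such that
\begin{align}
c_k(y)&=\prod_{j=1}^{L_k}\rho_{k+1}(\theta_{k,j}(y))^{(-jr_k)},\label{defc}\\
b_k(w)\,\omega&=c_k\Big(\sum_{j=1}^{L_k}x_k(jr_k)\otimes w\Big)\,\omega,\label{defb}\\
\rho_k(v,w,n)&=a_k(v)b_k(w)n.\label{defrho}
\end{align}
Moreover, with $W_k=\rho_k(\mathcal W_k)$:
\begin{itemize}
\item[(a)] The elements of $W_k$ have level at least $k$ and commute with $M$.
\item[(b)] $W_k$ commutes with $W_k^{(t)}$ for $|t|<r_k$.
\item[(c)] $W_{k+1}$ commutes with $W_k^{(jr_k)}$ for $1\leq j\leq L_k$.
\item[(d)] If $t-s\in\{r_k,2r_k,\ldots,L_kr_k\}$, then for $v,w\in V_k$
\[
b_k(w)^{(s)}a_k(v)^{(t)}=a_k(v)^{(t)}b_k(w)^{(s)}c_k(v\otimes w)^{(s)}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
We first work on $\Omega_1\times\cdots\times\Omega_m$. Let $\rho_{m+1}$ be trivial, and use \eqref{defc}--\eqref{defrho} as definitions for $k=m,m-1,\ldots,1$. Assume that $\rho_{k+1}$ is a homomorphism satisfying (a) and (b). Since $2(L_k+1)r_k\leq r_{k+1}$, the groups $W_{k+1}^{(t)}$ with $|t|<(L_k+1)r_k$ generate an abelian group $U$. In particular, $c_k$ is a homomorphism. Its values have level at least $k+1$, so they neither change $x_k$ nor depend on it. It follows that $b_k$ is a homomorphism, that
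\begin{equation}\label{shiftb}
b_k(w)^{(s)}\,\omega=c_k\Big(\sum_{j=1}^{L_k}x_k(s+jr_k)\otimes w\Big)^{(s)}\omega\qquad(s\in\Z),
\end{equation}
and that (a) and (d) hold. Also, $a_k(v)^{(t)}$ commutes with $b_k(w)^{(s)}$ whenever $t-s$ is not one of the numbers in (d).

For $-r_k<s\leq L_kr_k$, the permutation~\eqref{shiftb} has the form $\omega\mapsto F(x_k)\omega$, where $F$ takes values in $U$. Permutations of this form commute with each other and with $U$. The permutations $a_k(v)^{(t)}$ also commute with each other and with $U$. This shows that $\rho_k$ is a homomorphism and proves (b) and (c), completing the induction.

By downward induction on $k$, the permutations constructed for $m+1$ induce those constructed for $m$. Hence they define permutations of $\Omega$ with the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $A$ be the group generated by the $W_1^{(t)}$, $t\in\Z$, and let $B$ be generated by $W_1$ and $z$. By~\eqref{defc} and the choice of the maps $\theta_{k,j}$,
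\begin{equation}\label{contains}
W_{k+1}\subseteq c_k(V_k\otimes V_k)^{(ir_k)}\qquad(1\leq i\leq L_k).
\end{equation}
Together with (d), this shows inductively that $W_k\subseteq A$ for all $k$. So (ii) follows from (a).

To see that $A$ is locally finite, let $A(k,R)$ be the group generated by the $W_k^{(t)}$ with $|t|\leq R$. By (b) it is finite if $2R<r_k$. In general, put $R'=R+L_kr_k$. By~\eqref{shiftb}, an element of $A(k,R)$ first applies an element of $A(k+1,R')$ depending only on the restriction of $x_k$ to $[-R,R']$, and then adds constants to the $N_k$-component and to the $x_k(t)$ with $|t|\leq R$. Thus $A(k,R)$ is finite if $A(k+1,R')$ is finite. For fixed $R$ and large $m$ we have
\[
2\Big(R+\sum_{k<m}L_kr_k\Big)<r_m,
\]
so $A(1,R)$ is finite for every $R$. Hence $A$ is locally finite. As $z$ has infinite order, $B=A\rtimes\gz$.

It remains to prove (iii). Put $L=L_k$, let $P_j$ be the projection of $\ell^2(B)$ onto the vectors fixed by $W_k^{(jr_k)}$, and let $\mathscr K$ be the range of $\lambda(1-p_{W_{k+1}})$. By (c), $\mathscr K$ is invariant under $P_1,\ldots,P_L$, and we regard these as operators on $\mathscr K$. For $1\leq i<j\leq L$, (d) allows us to apply Lemma~\ref{heis} to $a_k^{(jr_k)}$, $b_k^{(ir_k)}$ and $c_k^{(ir_k)}$. In view of~\eqref{contains} we get $\|P_jP_i\|\leq2^{-k}=1/L$. The operator $\sum_jP_j$ has the same norm as the operator matrix $(P_iP_j)_{i,j}$, so
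\[
\Big\|\sum_{j=1}^LP_j\Big\|\leq1+\frac{L-1}L\leq2.
\]
Since $\lambda(p_{W_k}z^{-jr_k})\xi=\lambda(z^{-jr_k})P_j\xi$ for $\xi\in\mathscr K$, every unit vector $\xi\in\mathscr K$ satisfies
\[
\|\lambda(p_{W_k}\sigma_k)\xi\|^2\leq\frac1L\sum_{j=1}^L\|P_j\xi\|^2\leq\frac2L.\qedhere
\]
\end{proof}

\section{A central extension from a square complex}\label{square}
If $M_i$ is a copy of $M$, we write $N_{i,k}$ for the corresponding copy of $N_k$, and we put $M_{i,n}=\bigoplus_{k\leq n}N_{i,k}$.

\begin{theorem}\label{thmGamma}
There is a group $\tG$ with a central element $z$ of infinite order and two subgroups $M_1,M_2$ isomorphic to $M$, which has the following properties. Here $\Gamma=\tG/\gz$, and $M_i$ is identified with its image in $\Gamma$.
\begin{itemize}
\item[(i)] There are functions $f_1,f_2:\tG\to\Z$ with $f_i(e)=0$, $|f_1-f_2|\leq24$ and
\[
f_i(gmz^n)=f_i(g)+n\qquad(g\in\tG,\ m\in M_i,\ n\in\Z).
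\]
\item[(ii)] $\Gamma$ is generated by $M_1$ and $M_2$.
\item[(iii)] The subgroup $\Gamma_n$ of $\Gamma$ generated by $M_{1,n}$ and $M_{2,n}$ satisfies $\Gamma_n\cap M_i=M_{i,n}$. It acts with finite stabilizers on a locally finite CAT(0) square complex, in which each $M_{i,n}$ fixes a vertex.
\item[(iv)] In $\C[\tG]$ we have $\|p_{N_{1,k}}p_{N_{2,k}}(1-z)\|_*\leq4\cdot2^{-3k^2}$ for all $k$.
\end{itemize}
\end{theorem}

We begin with a locally finite group $D$ and a complex on which it acts. Let $E_k$ be the field with $q_k=2^{6k^2}$ elements. Let $H_k$ be the group of upper unitriangular $3\times3$ matrices over the field with $q_k^4$ elements. Denote by $X_k$, $Y_k$ and $Z_k$ its subgroups of elementary matrices in the positions $(1,2)$, $(2,3)$ and $(1,3)$. Thus $Z_k$ is the center, and $X_k,Y_k$ generate $H_k$. Let $S_k,T_k$ be copies of $E_k^2$, and fix group isomorphisms
\[
s:E_k^2\to S_k,\qquad t:E_k^2\to T_k,\qquad c:E_k^2\times E_k^2\to Z_k.
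\]
Put
\[
D=\bigoplus_{k=1}^\infty(S_k\times H_k\times T_k),\qquad D_n=\bigoplus_{k=1}^n(S_k\times H_k\times T_k),\qquad H=\bigoplus_{k=1}^\infty H_k.
\]
The groups $N_{1,k}=S_kX_k$ and $N_{2,k}=Y_kT_k$ are elementary abelian of order $q_k^6$, so they are copies of $N_k$. Put $M_i=\bigoplus_kN_{i,k}$. Then $M_1\cap M_2=\{e\}$, and distinct elements of $\bigoplus_kZ_k$ lie in distinct double cosets $M_1dM_2$. For $u,w\in E_k^2$ define central elements of $D$ by
\[
\alpha_u=c(u,0)t(u)\quad\mbox{and}\quad\beta_w=s(w)c(0,w).
\]

Let $\Sigma$ be the following square complex. Its vertices are of four types: the elements of $D/M_1$, of $D/H$, of $D/M_2$ and of $D\times\N$. Those of the last type are called \emph{cone vertices}. The $1$-skeleton is the simple graph with edges
\[
\{dM_1,dH\},\quad\{dH,dM_2\},\quad\{(d,k),d\alpha_uM_1\},\quad\{(d,k),d\beta_wM_2\},
\]
where $d\in D$, $k\in\N$ and $u,w\in E_k^2$. For each $d$, each $k$ and each edge $u\sim w$ of $\Theta(E_k)$ we attach a square along the cycle
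\begin{equation}\label{sq}
(d,k),\quad d\alpha_uM_1,\quad d\alpha_u\beta_wH,\quad d\beta_wM_2.
\end{equation}
This is a cycle, because the third coset shares the element $d\alpha_us(w)$ with the second and the element $d\beta_wt(u)$ with the fourth. We orient the square by the order in~\eqref{sq} and give it the \emph{weight} $h(u,w)$. The group $D$ acts faithfully on $\Sigma$ by left multiplication, preserving types, orientations and weights. Let $\Sigma_n$ be the finite subcomplex obtained by allowing only $d\in D_n$ and $k\leq n$.

\begin{lemma}\label{npc}
The complex $\Sigma$ is connected and non-positively curved, and $\Sigma_n$ is locally convex in $\Sigma$. The link of a cone vertex $(d,k)$ is $\Theta(E_k)$.
\end{lemma}
\begin{proof}
The complex is connected since $M_1$ and $M_2$ generate $D$. The cosets $\alpha_uM_1$ are distinct, as are the cosets $\beta_wM_2$, which gives the last assertion.

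We claim that the square~\eqref{sq} is determined by either pair of opposite vertices, and that it lies in $\Sigma_n$ if this pair does. For the pair containing the cone vertex this is clear, since $\alpha_u\beta_wH=s(w)t(u)H$. The other pair determines the double coset
\[
M_1\alpha_u^{-1}\beta_wM_2=M_1c(u,w)M_2,
\]
and hence the element $c(u,w)\in Z_k$. This element is non-trivial because $u\sim w$, so it determines $k$, $u$ and $w$. As $\alpha_u$ and $\beta_w$ are central, we then know $dM_1$ and $dM_2$, and hence $d$. If the pair lies in $\Sigma_n$, then the double coset meets $D_n$, which forces $k\leq n$. Consequently $d\in D_nM_1\cap D_nM_2=D_n$. This proves the claim.

The link of any vertex is bipartite, according to the types of the neighbors. By the claim it has no multiple edges, and the links of $\Sigma_n$ are full subgraphs of the links of $\Sigma$. These are the link conditions for non-positive curvature and for local convexity.
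\end{proof}

It follows that the universal cover $\hS$ of $\Sigma$ is CAT(0), and that each component of the preimage of $\Sigma_n$ is convex in $\hS$ (cf.~\cite[Chapters~II.4 and~II.5]{BH}). Let $\Gamma$ be the group of all automorphisms of $\hS$ which cover an element of $D$. The squares of $\hS$ inherit orientations and weights, and $\Gamma$ preserves them.

\begin{lemma}\label{cochain}
There is an integer valued $1$-cochain $\kappa$ on $\hS$, with $|\kappa|\leq6$, whose sum around each square is the weight of that square.
\end{lemma}
\begin{proof}
Since $\hS$ is contractible, there is an integer valued $1$-cochain $\kappa_0$ with the required sums. We modify it by a coboundary.

Let $\gamma$ be a closed edge path of length $|\gamma|\geq1$, and choose a disc diagram for $\gamma$ with the least possible number $m$ of squares. The diagram is reduced, so the link of an interior vertex is mapped to a cycle without backtracking in a link of $\hS$. By Lemma~\ref{npc} and Lemma~\ref{graph}, at least four corners meet at each interior vertex, and at least six if it is a cone vertex. Assign the angle $\pi/3$ to the corners at cone vertices and $\pi/2$ to all other corners. Then every square has curvature $-\pi/6$, the interior vertices have curvature at most $0$, and each of the at most $|\gamma|$ boundary vertices has curvature at most $\pi$. The total curvature is $2\pi$ by the combinatorial Gauss--Bonnet theorem (cf.~\cite{MW}), so $m\leq6|\gamma|$. The weights being $0$ or $1$, we conclude that
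\begin{equation}\label{isop}
|\kappa_0(\gamma)|\leq6|\gamma|.
\end{equation}

Fix a vertex $v_0$. For a vertex $v$, let $F(v)$ be the infimum of $6|\gamma|+\kappa_0(\gamma)$ over all edge paths $\gamma$ from $v_0$ to $v$. Closing up $\gamma$ with a fixed path and using~\eqref{isop}, we see that $F(v)$ is finite. For every oriented edge $(v,v')$,
\[
\kappa(v,v'):=\kappa_0(v,v')+F(v)-F(v')\geq-6.
\]
Since $\kappa(v',v)=-\kappa(v,v')$, we have $|\kappa|\leq6$.
\end{proof}

Let $\Xi$ be the graph whose vertices are the pairs $(v,n)$, with $v$ a vertex of $\hS$ and $n\in\Z$, and in which $(v,n)$ is joined to $(v',n+\kappa(v,v'))$ for each edge $(v,v')$ of $\hS$. It covers the $1$-skeleton of $\hS$, and hence that of $\Sigma$. We call $n$ the \emph{height} of $(v,n)$, and we put $z(v,n)=(v,n+1)$.

Let $\tG$ be the group of automorphisms of $\Xi$ of the form $(v,n)\mapsto(gv,n+\eta(v))$, with $g\in\Gamma$ and $\eta$ integer valued. Such a map is an automorphism exactly when
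\[
\eta(v')-\eta(v)=\kappa(gv,gv')-\kappa(v,v')
\]
for all edges. The right hand side sums to zero around every square, and $\hS$ is simply connected. So for each $g\in\Gamma$ there is a solution $\eta$, unique up to a constant. Thus $z$ is central in $\tG$ and $\tG/\gz=\Gamma$.

The kernel of $\Gamma\to D$ is the deck group of $\hS$. Therefore the kernel of $\tG\to D$ acts simply transitively on each fiber of $\Xi\to\Sigma$, which gives the following lifting property:
\begin{itemize}
\item[(L)] If $\xi,\xi'$ are vertices of $\Xi$ and $d\in D$ maps the image of $\xi$ in $\Sigma$ to that of $\xi'$, then exactly one element of $\tG$ lies over $d$ and maps $\xi$ to $\xi'$.
\end{itemize}
Lift the path $M_1,H,M_2$ of $\Sigma$ to a path $\xi_1,\xi_0,\xi_2$ in $\Xi$. By (L), we can identify the groups $M_1$, $H$ and $M_2$ with the stabilizers of $\xi_1$, $\xi_0$ and $\xi_2$ in $\tG$. By uniqueness of lifts of edges, these identifications agree on $M_1\cap H=\bigoplus X_k$ and on $H\cap M_2=\bigoplus Y_k$.

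\begin{proof}[Proof of Theorem~\ref{thmGamma} (i)--(iii)]
Let $f_i(g)$ be the height of $g\xi_i$ minus the height of $\xi_i$. The vertices $g\xi_1$ and $g\xi_2$ are joined by a path of length two, so their heights differ by at most $12$. This gives (i).

Let $v_1,v_0,v_2$ be the images of $\xi_1,\xi_0,\xi_2$ in $\hS$, and let $\Delta$ be the subgraph of $\hS$ spanned by the vertices which are not cone vertices. The links of the cone vertices are connected, so a path through a cone vertex can be rerouted along the far sides of the adjacent squares. Hence $\Delta$ is connected. The subgroup $\Gamma^\circ$ of $\Gamma$ generated by $M_1$ and $M_2$ contains $H$. The union of the $\Gamma^\circ$-translates of the path $v_1,v_0,v_2$ therefore contains all edges of $\Delta$ at each of its vertices, so it is all of $\Delta$. Thus $\Gamma v_1=\Gamma^\circ v_1$. Since $\Gamma^\circ$ contains the stabilizer of $v_1$, we get (ii).

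The image of $\Gamma_n$ in $D$ lies in $D_n$, so $\Gamma_n\cap M_i=M_{i,n}$. Let $\hS_n$ be the component of the preimage of $\Sigma_n$ which contains $v_1,v_0,v_2$. It is a locally finite CAT(0) square complex. The group $M_{i,n}$ preserves the preimage of $\Sigma_n$ and fixes $v_i$, so $\Gamma_n$ preserves $\hS_n$. The vertex stabilizers in $\Gamma_n$ embed into $D_n$, so they are finite. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmGamma} (iv)]
Fix $k$, put $q=q_k$ and $p_i=p_{N_{i,k}}$, and choose a vertex $o$ of $\Xi$ over $(e,k)$. For $u,w\in E_k^2$, let $g_u\in\tG$ be the element over $\alpha_u$ which maps $\xi_1$ to the neighbor of $o$ over $\alpha_uM_1$. Likewise, let $g_w'$ be the element over $\beta_w$ which maps $\xi_2$ to the neighbor of $o$ over $\beta_wM_2$.

Suppose that $u\sim w$, and form the product $\gamma=s(w)c(u,w)t(u)$ in $\tG$, with the factors taken in $M_1$, $H$ and $M_2$. Then $g_u\gamma$ lies over $\beta_w$, and the path
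\[
o,\quad g_u\xi_1,\quad g_us(w)\xi_0,\quad g_u\gamma\xi_2
\]
lifts the first three sides of the square~\eqref{sq} with $d=e$. By Lemma~\ref{cochain}, the lift of the fourth side ends at $z^{h(u,w)}o$. Hence $g_u\gamma\xi_2=z^{h(u,w)}g_w'\xi_2$, and (L) yields
\[
g_u^{-1}g_w'=s(w)c(u,w)t(u)z^{-h(u,w)}\qquad(u\sim w).
\]
We have $p_1s(w)=p_1$ and $t(u)p_2=p_2$. So Lemma~\ref{basic} (i), (iii) and Lemma~\ref{graph} give
\begin{equation}\label{signed}
\Big\|\frac1{q^3}\sum_{u\sim w}J_{u,w}\,p_1c(u,w)p_2\,z^{-h(u,w)}\Big\|_*\leq\frac{q^2\sqrt{2q}}{q^3}=\sqrt{\frac2q}.
\end{equation}
For $y\in Z_k$,
\[
p_1yp_2-p_1p_2=p_{S_k}\,p_{X_k}p_{Y_k}(1-p_{Z_k})(y-1)\,p_{T_k}.
\]
By Lemma~\ref{basic} (i), (ii) and Lemma~\ref{heis}, applied in $H_k$ with $V=F$ of order $q^4$, the norm $\|\cdot\|_*$ of this element is at most $2q^{-2}$. We may therefore delete the factors $c(u,w)$ from~\eqref{signed} at the cost of $2q^{-2}$. By Lemma~\ref{graph}, the proportion of edges with $h(u,w)=0$ is $\frac12(1+\frac1q)$, and so
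\[
\Big\|\frac12p_1p_2(1-z^{-1})+\frac1{2q}p_1p_2(1+z^{-1})\Big\|_*\leq\sqrt{\frac2q}+\frac2{q^2}.
\]
Since $q\geq64$, it follows that
\[
\|p_1p_2(1-z)\|_*=\|p_1p_2(1-z^{-1})\|_*\leq2\Big(\sqrt{\frac2q}+\frac2{q^2}+\frac1q\Big)\leq\frac4{\sqrt q}.\qedhere
\]
\end{proof}

\section{Two amalgamated products}\label{amalgam}
Let $B_i=A_i\rtimes\gz$ ($i=1,2$) be two copies of the group from Theorem~\ref{thmB}, with subgroups $W_{i,k}$, $N_{i,k}$ and $M_i$. The group $C_i=M_i\times\gz$ is a subgroup of each of $B_i$, $\tG$ and $\Gamma'=\Gamma\times\gz$. Put
\[
G=B_1\ast_{C_1}\tG\ast_{C_2}B_2\qquad\mbox{and}\qquad G'=B_1\ast_{C_1}\Gamma'\ast_{C_2}B_2.
\]
By Theorem~\ref{thmB} (i) and Theorem~\ref{thmGamma} (ii), each of these groups is generated by the finite set $W_{1,1}\cup W_{2,1}\cup\{z,z^{-1}\}$. We equip them with the corresponding left invariant word metrics.

\begin{theorem}\label{noAP}
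The group $G$ has neither the AP nor the weak Haagerup property.
\end{theorem}
\begin{proof}
Define probability measures on $B_i$ by
\[
\pi_{i,1}=p_{W_{i,1}}\quad\mbox{and}\quad\pi_{i,k+1}=\pi_{i,k}\,\sigma_k\,p_{W_{i,k+1}}\qquad(k\in\N),
\]
and probability measures on $G$ by
\[
\mu_k=\pi_{1,k}\,\pi_{2,k}^*\quad\mbox{and}\quad\nu_k=\pi_{1,k}\,\sigma_k\sigma_k^*\,\pi_{2,k}^*\qquad(k\in\N).
\]
Note that $\pi_{i,k}=\pi_{i,k}p_{W_{i,k}}=\pi_{i,k}p_{N_{i,k}}$. In particular, $\|\mu_k\|_\infty\leq|N_k|^{-1}\to0$. Since $z$ commutes with $N_{2,k}$,
\[
\mu_k-\nu_k=\pi_{1,k}\,p_{N_{1,k}}p_{N_{2,k}}(1-\sigma_k\sigma_k^*)\,\pi_{2,k}^*.
\]
The measure $\sigma_k\sigma_k^*$ is supported on powers $z^n$ with $|n|\leq L_kr_k$, and $1-z^n$ is, up to sign, a sum of $|n|$ translates of $1-z$. Hence Theorem~\ref{thmGamma} (iv) gives
\[
\|\mu_k-\nu_k\|_*\leq4L_kr_k2^{-3k^2}=4\cdot2^{k-2k^2}.
\]
On the other hand,
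\[
\pi_{i,k}\sigma_k-\pi_{i,k+1}=\pi_{i,k}\,p_{W_{i,k}}\sigma_k(1-p_{W_{i,k+1}}),
\]
and $B_i$ is amenable. By Theorem~\ref{thmB} (iii) and Lemma~\ref{basic} (ii), this element and its adjoint have norm $\|\cdot\|_*$ at most $2^{(1-k)/2}$. Replacing the two halves of $\nu_k$ one at a time, we find that
\[
\|\nu_k-\mu_{k+1}\|_*\leq2\cdot2^{(1-k)/2}.
\]
Thus $\sum_k\|\mu_{k+1}-\mu_k\|_*<\infty$, and Lemma~\ref{criterion} applies.
\end{proof}

For $G'$ we need the following known result. The first assertion is due to Guentner and Higson and to Mizuta, and the second to Niblo and Reeves.

\begin{proposition}[\cite{GH}, \cite{Miz}, \cite{NiR}]\label{cube}
A group which acts with finite stabilizers on a locally finite, finite dimensional CAT(0) cube complex has Cowling--Haagerup constant $1$ and has the Haagerup property.
\end{proposition}

\begin{theorem}\label{WA}
The group $G'$ satisfies $\Lambda(G')=1$ and has the Haagerup property.
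\end{theorem}
\begin{proof}
Comparing presentations, we see that $G'=G_0\rtimes\gz$, where
\[
G_0=A_1\ast_{M_1}\Gamma\ast_{M_2}A_2
\]
and $z$ acts trivially on $\Gamma$. A given finite subset of $G_0$ lies in the group generated by $\Gamma_n$ and finite subgroups $F_i\subseteq A_i$, for all large $n$. Choose $n$ so large that $F_i\cap M_i\subseteq M_{i,n}$, and replace $F_i$ by $F_iM_{i,n}$. This is a finite group because $M_i$ is central in $A_i$, and now $F_i\cap M_i=M_{i,n}=\Gamma_n\cap M_i$. By the normal form theorem (cf.~\cite{Ser}), the group generated by $F_1$, $\Gamma_n$ and $F_2$ is
\[
K=F_1\ast_{M_{1,n}}\Gamma_n\ast_{M_{2,n}}F_2.
\]
In the Bass--Serre tree of $K$, replace each vertex $g\Gamma_n$ by a copy of the complex from Theorem~\ref{thmGamma} (iii), and attach the edge $gM_{i,n}$ at the $g$-translate of a chosen vertex fixed by $M_{i,n}$. The result is a locally finite CAT(0) square complex on which $K$ acts with finite stabilizers. By Proposition~\ref{cube}, $K$ has both properties in the theorem. Extension by zero from a subgroup preserves Herz--Schur norms and positive definiteness, so $G_0$ has both properties as well.

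We pass to $G'$ by the usual averaging over an amenable quotient (cf.~\cite{SS}). Let $\varphi\in\MoA(G_0)$ be given by~\eqref{PQ}, let $I=\{1,\ldots,L\}$, and put
\[
\varphi_L(az^n)=\frac1L\sum_{j\in I\cap(I+n)}\varphi(z^{-j}az^j)\qquad(a\in G_0,\ n\in\Z).
\]
Then $\varphi_L$ has a representation~\eqref{PQ} on $G'$ with the map
\[
az^n\mapsto L^{-\frac12}\sum_{j\in I+n}P(z^{-j}az^j)\otimes\delta_j
\]
and the analogous map built from $Q$. Hence $\|\varphi_L\|_{\MoA(G')}\leq\|\varphi\|_{\MoA(G_0)}$, and $\varphi_L$ is positive definite if $\varphi$ is. If $\varphi$ has finite support or vanishes at infinity, then the same holds for $\varphi_L$. Finally, $\varphi_L\to1$ pointwise when first $\varphi\to1$ pointwise and then $L\to\infty$.
\end{proof}

\begin{theorem}\label{QI}
There is a bijection $\Phi:G\to G'$ such that $\Phi$ and $\Phi^{-1}$ are $49$-Lipschitz.
\end{theorem}
\begin{proof}
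Let $\bar\gamma\in\Gamma$ denote the image of $\gamma\in\tG$, and define $\phi_i:\tG\to\Gamma'$ by $\phi_i(\gamma)=\bar\gamma z^{f_i(\gamma)}$. By Theorem~\ref{thmGamma} (i), these maps are bijections which fix $e$ and satisfy
\begin{equation}\label{phi}
\phi_i(\gamma y)=\phi_i(\gamma)y\quad(y\in C_i),\qquad\phi_2(\gamma)\in\{\phi_1(\gamma)z^n:|n|\leq24\}.
\end{equation}

Let $\mathcal T$ be the Bass--Serre tree of $G$. Its vertices are the left cosets of $B_1$, $\tG$ and $B_2$, and its edges are the left cosets of $C_1$ and $C_2$, with $gC_i$ joining $gB_i$ to $g\tG$. Let $\mathcal T'$ be the corresponding tree for $G'$. By a \emph{chart} at a vertex of $\mathcal T$ we mean the following data, for some representative $g$ of the coset and some $g'\in G'$:
\begin{itemize}
\item at $gB_i$, the map $gb\mapsto g'b$ onto $g'B_i$;
\item at $g\tG$, the pair of maps $g\gamma\mapsto g'\phi_i(\gamma)$ ($i=1,2$) onto $g'\Gamma'$.
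\end{itemize}
A chart can be restricted to each adjacent edge. In the second case we use the $i$th map on the cosets of $C_i$. By~\eqref{phi}, every such restriction has the form $xy\mapsto x'y$ ($y\in C_i$). In this way a chart induces a bijection from the edges at its vertex to the edges at the image vertex. Conversely, a map $xy\mapsto x'y$ on an edge $xC_i$ is the restriction of a chart at either endpoint: take $g=x$ and $g'=x'$.

Starting with a chart at one vertex and moving outwards in $\mathcal T$, we can therefore choose charts at all vertices such that the two restrictions to each edge agree. The induced graph morphism $\mathcal T\to\mathcal T'$ is bijective on the edges at every vertex, so it is an isomorphism of trees. Hence the $i$th maps of the charts at the cosets of $\tG$ combine to a bijection $\Phi_i:G\to G'$. A coset of $B_i$ is the union of its adjacent edges, so on it $\Phi_i$ coincides with the chart chosen there. Consequently
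\begin{equation}\label{Phi}
\Phi_i(gb)=\Phi_i(g)b\quad(b\in B_i)\qquad\mbox{and}\qquad\Phi_2(g)=\Phi_1(g)z^{n(g)}
\end{equation}
for all $g\in G$, where $|n(g)|\leq24$.

Put $\Phi=\Phi_1$. For a generator $b\in B_1$ we have $\Phi(gb)=\Phi(g)b$, and for a generator $b\in B_2$ we have
\[
\Phi(gb)=\Phi(g)\,z^{n(g)}\,b\,z^{-n(gb)}.
\]
Thus $\Phi$ is $49$-Lipschitz. Since $z\in B_2$, \eqref{Phi} gives $\Phi_2^{-1}(\Phi_1(g))=gz^{-n(g)}$. So the inverse maps also satisfy relations of the form~\eqref{Phi}, and $\Phi^{-1}$ is $49$-Lipschitz.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Applications to operator algebras}\label{applications}
The \emph{uniform Roe algebra} $C_u^*(G)$ of a finitely generated group is the norm closure of the bounded operators on $\ell^2(G)$ whose matrices are supported within a bounded distance of the diagonal. By~\cite{Oza}, it is nuclear if and only if the reduced $C^*$-algebra $C_r^*(G)$ is exact. By~\cite[Theorem~2.1]{HK}, the AP of $G$ is equivalent to the operator approximation property (OAP) of $C_r^*(G)$, and also to the weak$^*$ OAP of the group von Neumann algebra.

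\begin{corollary}
The groups $G$ and $G'$ of section~\ref{amalgam} have isomorphic uniform Roe algebras. The algebra $C_r^*(G')$ has the completely contractive approximation property. The algebra $C_r^*(G)$ is exact and fails the OAP, and the von Neumann algebra of $G$ fails the weak$^*$ OAP.
\end{corollary}
\begin{proof}
By Theorem~\ref{QI}, the unitary $\delta_g\mapsto\delta_{\Phi(g)}$ conjugates $C_u^*(G)$ onto $C_u^*(G')$. By Theorem~\ref{WA}, $C_r^*(G')$ has the completely contractive approximation property, and hence is exact (cf.~\cite[Chapter~12]{BO}). So the common uniform Roe algebra is nuclear, and $C_r^*(G)$ is exact. The remaining assertions follow from Theorem~\ref{noAP}.
\end{proof}

\begin{remark}
By~\cite{Ish}, the groups $G$ and $G'$ are not measure equivalent. Our construction uses infinitely many relations and a large amount of torsion. It does not decide whether the AP is a quasi-isometry invariant among finitely presented groups, or among torsion-free groups.
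\end{remark}

\end{document}
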